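\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title{Stable nonlocal minimal cones in dimension four\\
and De Giorgi's conjecture in dimension five\\
for the fractional Allen-Cahn equation with $s\le 1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that half-spaces are the only stable cones, smooth away from the vertex, for the fractional perimeter of order $\alpha$ in $\R^4$, for every $\alpha\in(0,2/3]$. As a consequence, for every $s\in(0,1/3]$, the solutions of
$$(-\Delta)^su=u-u^3,\qquad |u|<1,$$
are one-dimensional if they are stable in $\R^4$, or monotone in $\R^5$. In the same range, nonlocal minimal surfaces are smooth in $\R^4$ and entire nonlocal minimal graphs in $\R^5$ are flat. The proof uses no compactness in the fractional parameter. It combines one test function, built from the flux of the normal, with a calibration centered at each point of the link.
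\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the symmetry of the critical points of the energy
$$
\FF(u,\Omega)=\frac12\iint_{\R^{2n}\setminus(\R^n\setminus\Omega)^2}
\frac{|u(x)-u(y)|^2}{|x-y|^{n+2s}}\,dx\,dy+\int_\Omega W(u)\,dx ,
$$
with $s\in(0,1)$ and $W(u)=(1-u^2)^2/4$. Up to a dilation, they are the solutions of the fractional Allen-Cahn equation
\begin{equation}\label{AC}
(-\Delta)^su+W'(u)=0\quad\text{in }\R^n,\qquad |u|<1.
\end{equation}
Palatucci, Savin and Valdinoci \cite{PSV} studied the one-dimensional layer of \eqref{AC}. They also showed that the solutions with
\begin{equation}\label{mono}
\partial_{x_n}u>0\quad\text{in }\R^n
\end{equation}
and with limits $\pm1$ as $x_n\to\pm\infty$ are local minimizers of $\FF$. The question behind their work is the fractional version of De Giorgi's conjecture: in low dimension, does \eqref{mono} force $u$ to depend on one Euclidean variable only?

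The answer is positive for $n=2$ \cite{CSM,SiV,CSi} and for $n=3$ \cite{CC,DFV}. It is also positive for $n=4$ and $s=1/2$ \cite{FS}, and for $n\le8$ and $s\ge1/2$ under the limit condition \cite{Sa}.

When $s<1/2$ the interfaces of $u$ are governed at large scale by the fractional perimeter of order
$$\alpha:=2s\in(0,1)$$
introduced in \cite{CRS}; see \cite{SV12,SV14}. By \cite{DSV,CCS25}, the problem then reduces to the classification of stable cones for this perimeter.

Let $E\subset\R^n$ be an open cone such that $S:=\partial E\setminus\{0\}$ is a nonempty smooth hypersurface, with outer normal $\nu$. We call $E$ a \emph{smooth stable cone} if
$$
P.V.\int_{\R^n}\frac{\chi_{\R^n\setminus E}(Y)-\chi_E(Y)}{|X-Y|^{n+\alpha}}\,dY=0
\quad\text{for any }X\in S
$$
and if, for any $\zeta\in C^\infty_c(S)$,
\begin{equation}\label{stab}
\int_S\!\int_S\frac{\big(1-\nu(X)\cdot\nu(Y)\big)\,\zeta^2(X)}{|X-Y|^{n+\alpha}}
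\le\frac12\int_S\!\int_S\frac{|\zeta(X)-\zeta(Y)|^2}{|X-Y|^{n+\alpha}} .
\end{equation}
Inequality \eqref{stab} says that the second variation of the fractional perimeter is nonnegative, see \cite{DPW,FFMMM}.

No substitute for Simons' theorem is known in this setting. Minimizing cones are flat in the plane \cite{SV13}. In higher dimension the known flatness results are perturbative, and hold in unspecified neighborhoods of the endpoints.
\begin{itemize}
\item For $\alpha$ close to $1$, flatness holds up to $n=7$: see \cite{CV} for minimizers and \cite{CCS20,CDSV,DSTV} for stable cones.
\item For $\alpha$ close to $0$, Tsiamis \cite{T} proved flatness in $\R^3$ and left open the dimensions $4$, $5$ and $6$. In $\R^7$ there are then nonflat stable cones \cite{DPW}, and even minimizing ones \cite{P}.
\end{itemize}
Our main result covers two thirds of the whole range of $\alpha$ in dimension four.

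\begin{theorem}\label{T1}
Let $n=4$ and $\alpha\in(0,2/3]$, or $n=3$ and $\alpha\in(0,1)$. Then every smooth stable cone in $\R^n$ is a half-space.
\end{theorem}

The three-dimensional statement is the simpler one. We include it because dimension reduction requires it. For the minimizers of the fractional perimeter we obtain the following.

\begin{theorem}\label{T2}
Let $\alpha\in(0,2/3]$. The boundary of a minimizer of the fractional perimeter of order $\alpha$ in an open subset of $\R^n$ is smooth if $n\le4$. If $n\ge5$, it is smooth outside a closed set of Hausdorff dimension at most $n-5$. Moreover, entire minimizing graphs in $\R^5$ are hyperplanes.
\end{theorem}

Going back to \eqref{AC}, we call a solution \emph{stable} if the second variation of $\FF$ at it is nonnegative.

\begin{theorem}\label{T3}
Let $s\in(0,1/3]$ and let $u$ be a solution of \eqref{AC}.
\begin{itemize}
\item[(i)] If $n\in\{3,4\}$ and $u$ is stable, then $u$ is one-dimensional.
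\item[(ii)] If $n\le5$ and $u$ satisfies \eqref{mono}, then $u$ is one-dimensional.
\end{itemize}
\end{theorem}

No condition at infinity is needed in (ii). These results do not settle the whole problem. The case $n=4$ of Theorem~\ref{T1} remains open between $\alpha=2/3$ and the range of \cite{CDSV}, and we prove nothing about cones in $\R^5$ and $\R^6$; see Remark~\ref{limit}.

Let us describe the proof of Theorem~\ref{T1}. Let $\Sigma$ be the link of the cone, and let $b$ be the integral of $\nu$ over $\Sigma$, divided by the area of an equator. We test stability with
$$\varphi:=1-b\cdot\nu ,$$
which vanishes identically only for half-spaces. Since $b\cdot\nu$ is a Jacobi field, the total nonlocal curvature of $\Sigma$ is bounded above by a quadratic expression in $\varphi$. On the other hand, $\varphi(x)$ is also a weighted measure of the symmetric difference between $E$ and its tangent half-space at $x$. A calibration converts this into a lower bound, again of order $\varphi^2(x)$, for the nonlocal curvature at the point $x$. In the stated range the lower bound has the larger constant, so $\varphi\equiv0$.

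Some ingredients come from earlier work. The passage to the link by Hardy's inequality is that of \cite{DPW,CCS20,T}. Translations are used to extract information from minimality or stability in \cite{SV13,CSV}, and cones with almost constant normal are treated in \cite{T}. Test functions depending on the tilt of the normal are classical \cite{SS}. Our vector fields are modeled on the one with which H\'elein calibrated circles \cite{H}.

We derive the stability inequality in Section~\ref{S2} and the calibration in Section~\ref{S3}. Theorem~\ref{T1} is proved in Section~\ref{S4}, and Theorems~\ref{T2} and~\ref{T3} in Section~\ref{S5}. The one-variable computations are collected in the Appendix.

\section{Stability on the link}\label{S2}

Let $E$ be a smooth stable cone in $\R^n$, $n\ge3$. We write $\Omega:=E\cap\mathbb S^{n-1}$ and $\Sigma:=S\cap\mathbb S^{n-1}$, and we denote by $\sigma$ the surface measure of $\Sigma$. Integrals without a domain are taken over $\Sigma$ or $\Sigma\times\Sigma$. For $x,y\in\Sigma$ we put
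$$c:=x\cdot y,\qquad \tau:=\nu(x)\cdot\nu(y).$$
We set
$$p:=\frac{n+\alpha}2,\qquad a:=\frac{n-2-\alpha}2,\qquad P(t,c):=(2\cosh t-2c)^{-p},$$
and we introduce, for $c\in[-1,1)$, the kernels
$$
k(c):=\int_\R P(t,c)\,dt,\qquad K(c):=\int_\R\cosh(at)P(t,c)\,dt,\qquad D:=K-k .
$$
They are positive and increasing, and
\begin{equation}\label{Krho}
K(c)=\int_0^\infty\rho^{n-2}(1+\rho^2-2\rho c)^{-p}\,d\rho .
\end{equation}
We have $K\le C|x-y|^{1-n-\alpha}$ and $D\le C|x-y|^{3-n-\alpha}$, with $C$ depending on $n$ and $\alpha$. Hence $D$ and $|x-y|^2K$ are integrable on $\Sigma$.

For $f,g\in C^\infty(\Sigma)$, let
$$
\QQ(f,g):=\frac12\iint\big(f(x)-f(y)\big)\big(g(x)-g(y)\big)K-\iint(1-\tau)K\,f(x)g(x).
$$
By translation invariance, the components of $\nu$ are Jacobi fields. On the link this reads (see \cite[Section 2]{T})
\begin{equation}\label{jac0}
P.V.\int\big(\nu(x)-\nu(y)\big)K\,d\sigma(y)=\nu(x)\int(1-\tau)K\,d\sigma(y),
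\end{equation}
and, in weak form,
\begin{equation}\label{jac}
\QQ(e\cdot\nu,g)=0\quad\text{for any }e\in\R^n\text{ and }g\in C^\infty(\Sigma).
\end{equation}

The next lemma is known \cite{CCS20,T}. We recall its proof.

\begin{lemma}\label{link}
For any $f\in C^\infty(\Sigma)$,
$$\QQ(f,f)+\iint D\,f(x)f(y)\ge0 .$$
\end{lemma}

\begin{proof}
For $X=e^tx$ and $Y=e^{t'}y$, the measure in \eqref{stab} is
$$|X-Y|^{-n-\alpha}\,d\HH^{n-1}(X)\,d\HH^{n-1}(Y)=e^{a(t+t')}P(t-t',c)\,dt\,dt'\,d\sigma(x)\,d\sigma(y).$$
We take $\zeta(X)=e^{-at}\psi$, with $\psi=\eta(t)f(x)$, $\eta\in C_c^\infty(\R)$ and $\int_\R\eta^2=1$. The left side of \eqref{stab} is then $\iint(1-\tau)Kf^2(x)$.

Let us mark by a prime the values at $(t',y)$. Then
\begin{align*}
e^{a(t+t')}|\zeta-\zeta'|^2&=(\psi-\psi')^2+(e^{a(t'-t)}-1)\psi^2+(e^{a(t-t')}-1)\psi'^2,\\
(\psi-\psi')^2&=\eta\eta'(f-f')^2+(\eta-\eta')(\eta f^2-\eta'f'^2).
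\end{align*}
We integrate over $|t-t'|>\varepsilon$ and let $\varepsilon\to0$. By symmetry, the right side of \eqref{stab} equals
$$
\iint Df^2(x)+\frac12\iint\int_{\R^2}\big[\eta\eta'(f-f')^2+(\eta-\eta')^2f^2\big]P(t-t',c)\,dt\,dt' .
$$
We replace $\eta$ by $L^{-1/2}\eta(t/L)$ and send $L\to\infty$. The term with $(\eta-\eta')^2$ is $O(L^{-2})$, and we get
$$\iint(1-\tau)Kf^2(x)\le\iint Df^2(x)+\frac12\iint\big(f(x)-f(y)\big)^2k .$$
Since $k=K-D$, this is the claim.
\end{proof}

For a parameter $\lambda\in[0,1/3]$, we now define
\begin{equation}\label{defphi}
b:=\frac1{|\mathbb S^{n-2}|}\int\nu\,d\sigma,\qquad
\varphi:=1-b\cdot\nu,\qquad
\Lambda:=1-\lambda\, b\cdot\nu=1-\lambda+\lambda\varphi .
\end{equation}

\begin{proposition}\label{main}
We have
\begin{equation}\label{key}
\iint(1-\tau)K\,\Lambda(x)\le\iint D\,\varphi(x)\varphi(y).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{jac}, $\QQ(\varphi,\varphi)=\QQ(1,1)=\QQ(1,\Lambda)=-\iint(1-\tau)K\Lambda(x)$. It remains to take $f=\varphi$ in Lemma~\ref{link}.
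\end{proof}

The following lemma will allow us to remove a constant from both kernels in \eqref{key}.

\begin{lemma}\label{const}
We have $|b|\le1$, so that $0\le\varphi\le2$. If $n=4$, then
\begin{equation}\label{consteq}
\Big(\int\varphi\Big)^2\le\iint(1-\tau)\Lambda(x)+\frac{2\pi}5\int\varphi^2 .
\end{equation}
\end{lemma}

\begin{proof}
By the divergence theorem, $\int\nu\,d\sigma=-(n-1)\int_\Omega y\,dy$. Among the sets with the volume of $\Omega$, a spherical cap maximizes the length of this vector and minimizes the perimeter. If $r$ is the radius of the cap and $A:=\sigma(\Sigma)/|\mathbb S^{n-2}|$, we obtain
$$|b|\le\sin^{n-1}r\qquad\text{and}\qquad A\ge\sin^{n-2}r .$$
In particular $|b|\le1$.

Let $n=4$ and $z:=|b|^2/A$. Then $z\le\sin^4r$, so $\xi:=\sqrt z\le\min\{1,A\}$. In the rest of this proof we integrate with respect to $\sigma/4\pi$, and we set $m:=b\cdot\nu$. We have
$$\int m=Az,\qquad \int m^2\ge Az^2,\qquad \int\varphi=A(1-z),\qquad\int\varphi^2\ge A(1-z)^2 .$$
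Moreover, the integral of $1-\tau$ in the variable $y$ is $A-m(x)$. Therefore
\begin{align*}
\Big(\int\varphi\Big)^2-\iint(1-\tau)\Lambda
&=A^2(1-z)^2-\int(A-m)(1-\lambda m)\\
&\le Az\big[1-\lambda z-A(2-z-\lambda)\big]\\
&\le A\xi^2(1-\xi)\big(1-\tfrac23\xi-\xi^2\big).
\end{align*}
In the last step we used $A\ge\xi$ inside the bracket, and then $\lambda\le1/3$.

With $\xi=\frac12+t$ and $|t|\le\frac12$,
$$
(1-\xi)(1+\xi)^2-10\xi^2\big(1-\tfrac23\xi-\xi^2\big)
=\tfrac1{12}-\tfrac34t+t^2\big(\tfrac{25}2+\tfrac{77}3t+10t^2\big).
$$
This is positive. Indeed, the last bracket is positive for $t\in[-\frac12,0]$, and it is at least $\frac{25}2$ for $t\ge0$. Hence the difference above is at most $\frac1{10}A(1-z)^2\le\frac1{10}\int\varphi^2$. Returning to the measure $\sigma$ gives \eqref{consteq}.
\end{proof}

\section{Calibrations centered at a point of the link}\label{S3}

In this section $x\in\Sigma$ is fixed, $\nu_0:=\nu(x)$, and all the integrals over $\Sigma$ are in the variable $y$. We use polar coordinates
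$$y=\cos\theta\,x+\sin\theta\,\omega,\qquad c=\cos\theta,$$
where $\omega$ ranges over the unit sphere $\mathbb S^{n-2}$ of $x^\perp$. The vectors
$$e_\theta:=\partial_\theta y\qquad\text{and}\qquad\nu_0^\perp:=\nu_0-(\omega\cdot\nu_0)\,\omega$$
are orthogonal and tangent to $\mathbb S^{n-1}$ at $y$.

Let $v:=1$ outside $\Omega$ and $v:=-1$ in $\Omega$. We define
$$
G(c):=\frac{\int_{\mathbb S^{n-2}}v(y)\,(\omega\cdot\nu_0)\,d\omega}{\int_{\mathbb S^{n-2}}|\omega\cdot\nu_0|\,d\omega},
\qquad H:=1-G .
$$
Thus $0\le H\le2$, and $H(c)\to0$ as $c\to1$ because $\Sigma$ is smooth at $x$. The function $H$ measures the distance between $\Omega$ and its tangent hemisphere at $x$. We also set $\gamma_n:=|\mathbb S^{n-3}|$, so that $\gamma_3=2$ and $\gamma_4=2\pi$, and
$$
M(c):=\frac{\int_{-1}^c(1-t^2)^{\frac{n-2}2}\,dt}{\int_{-1}^1(1-t^2)^{\frac{n-2}2}\,dt}.
$$

\begin{lemma}\label{flux}
Let $A$ be continuous and $B$ be Lipschitz on $[-1,1]$, and let
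$$Z(y):=A(c)\,\nu_0^\perp+B(c)\,(\omega\cdot\nu_0)\,e_\theta .$$
Then $|Z|\le\max\{|A|,|B|\}$ and
\begin{equation}\label{fluxeq}
\int Z\cdot\nu=\gamma_n\int_{-1}^1G\,\Big[A\,(1-c^2)^{\frac{n-4}2}+\frac{\big(B\,(1-c^2)^{\frac{n-2}2}\big)'}{n-2}\Big]\,dc .
\end{equation}
\end{lemma}

\begin{proof}
The bound follows from $|\nu_0^\perp|^2+(\omega\cdot\nu_0)^2=1$. To prove \eqref{fluxeq} we may assume, by uniform approximation, that $A$ is smooth. On the sphere,
$$
\operatorname{div}Z=(\omega\cdot\nu_0)\Big[-\frac{(n-2)A}{\sin\theta}+\frac{\partial_\theta(B\sin^{n-2}\theta)}{\sin^{n-2}\theta}\Big].
$$
Since $Z$ is bounded, the poles $\pm x$ give no contribution in the divergence theorem, and $\int Z\cdot\nu=-\frac12\int_{\mathbb S^{n-1}}v\operatorname{div}Z$. We conclude by integrating in $\omega$, recalling that $\int_{\mathbb S^{n-2}}|\omega\cdot\nu_0|\,d\omega=2\gamma_n/(n-2)$.
\end{proof}

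The projection of $\nu_0$ on the tangent space at $y$ is $\nu_0^\perp+c\,(\omega\cdot\nu_0)e_\theta$. Taking $A=F$ and $B=cF$, with $F$ Lipschitz, we thus find
\begin{equation}\label{Ftau}
\int F(c)\,\tau=\frac{\gamma_n}{n-2}\int_{-1}^1G\,(1-c^2)^{\frac{n-2}2}\big[(n-1)F+cF'\big]\,dc .
\end{equation}
For a hemisphere $G\equiv1$. In that case \eqref{Ftau} is the integral of $F$ over an equator through $x$, namely
$$\HH(F):=\gamma_n\int_{-1}^1F\,(1-c^2)^{\frac{n-4}2}\,dc .$$
We draw two consequences. First, the choice $F\equiv1$ gives $b\cdot\nu_0=\int_{-1}^1G\,dM$, that is,
\begin{equation}\label{moment}
\varphi(x)=\int_{-1}^1H\,dM .
\end{equation}
Second, since $G\le1$,
\begin{equation}\label{upper}
\int F(c)\,\tau\le\HH(F)\qquad\text{if }(n-1)F+cF'\ge0 .
\end{equation}
By truncation from above, \eqref{upper} extends to any nondecreasing, locally Lipschitz $F:[-1,1)\to[0,\infty)$ with $F\le D$ and $(n-1)F+cF'\ge0$.

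Now we bound the nonlocal curvature at $x$ from below. We split $H=H_1+H_2$, where $H_1:=\min\{H,1\}$ and $H_2:=(H-1)_+$, and we set
$$\varphi_i:=\int_{-1}^1H_i\,dM\in[0,1],\qquad i=1,2.$$
By \eqref{moment}, $\varphi_1+\varphi_2=\varphi(x)$. Since $0\le H_i\le1$, the bathtub principle gives
\begin{equation}\label{bath}
\int_{-1}^12M\,H_i\,dM\ge\varphi_i^2 .
\end{equation}

\begin{proposition}\label{calib}
Let $w:[-1,1)\to[0,\infty)$ be continuous and let $\beta\ge0$ be such that
\begin{equation}\label{hyp}
w(c)\,(1+c)(1-c^2)^{\frac{n-2}2}\ge(n-2)\,\beta\,M^2(c)\quad\text{for any }c\in[-1,1).
\end{equation}
Then
$$
\int w(c)(1-\tau)\ge\gamma_n\Big[\beta(\varphi_1^2+\varphi_2^2)+2\int_{-1}^1w\,H_2\,(1-c^2)^{\frac{n-4}2}\,dc\Big].
$$
\end{proposition}

\begin{proof}
Let $\chi$ be a nonincreasing smooth function, equal to $1$ for $c\le1-2\varepsilon$ and to $0$ for $c\ge1-\varepsilon$. Let $q:[-1,1]\to[0,2]$ be continuous. We take in Lemma~\ref{flux}
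$$A:=-q\,w\,\chi,\qquad B:=-(n-2)\,\beta\,M^2\chi\,(1-c^2)^{-\frac{n-2}2}.$$
By \eqref{hyp}, $|A+w|\le w$ and $|B+cw|\le w$. So the tangential part of $Z+w\nu_0$ has length at most $w$, and consequently
$$Z\cdot\nu\le w(1-\tau)\quad\text{on }\Sigma.$$
Since $M^2\chi$ vanishes at $\pm1$, its derivative has zero integral, and \eqref{fluxeq} gives
$$
\frac1{\gamma_n}\int w(1-\tau)\ge\beta\int_{-1}^1H\,(M^2\chi)'\,dc-\int_{-1}^1q\,w\,\chi\,G\,(1-c^2)^{\frac{n-4}2}\,dc .
$$
We let $q$ tend almost everywhere to $2$ on $\{G<0\}$ and to $0$ elsewhere, so that $-qG\to2H_2$. Then we let $\varepsilon\to0$. The term containing $\chi'$ tends to zero, because $H(c)\to0$ as $c\to1$. The claim now follows from \eqref{bath}.
\end{proof}

\section{Flatness of stable cones - Proof of Theorem~\ref{T1}}\label{S4}

It is enough to show that $\varphi\equiv0$. Indeed, since $|b|\le1$, this gives $\nu\equiv b$. Then $x\cdot b=0$ on $\Sigma$, so $\Sigma$ is an equator. In both dimensions we use the inequality
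\begin{equation}\label{schur}
\iint F\,\varphi(x)\varphi(y)\le\iint F\,\varphi^2(x)\le\iint F\,(1-\tau)\,\varphi^2(x)+\HH(F)\int\varphi^2 ,
\end{equation}
valid for any kernel $F\ge0$ to which \eqref{upper} applies.

\begin{proof}[Proof of Theorem~\ref{T1} for $n=3$]
We take $\lambda=1/3$. For $c<0$ we have $|c|D'\le p|c|D/(1-c)\le D$, hence \eqref{schur} applies to $F=D$. By \eqref{key},
$$\iint w_x(c)(1-\tau)\le\HH(D)\int\varphi^2,\qquad w_x:=\Lambda(x)K-\varphi^2(x)D .$$
By Lemma~\ref{L3}(i),
$$w_x\ge k\,\min\big\{\Lambda,\ \Lambda-(\tfrac4\pi-1)(\varphi^2-\Lambda)\big\}\ge0.6\,k .$$
The last step is checked at $\varphi=0$ and $\varphi=2$, since the minimum is concave in $\varphi$. By Lemma~\ref{L3}(ii), Proposition~\ref{calib} applies with $\beta=1.8\,k(0)$. As $2(\varphi_1^2+\varphi_2^2)\ge\varphi^2$, we obtain
$$1.8\,k(0)\int\varphi^2\le\HH(D)\int\varphi^2 .$$
Since $\HH(D)\le1.7\,k(0)$ by Lemma~\ref{L3}(iii), we conclude that $\varphi\equiv0$.
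\end{proof}

In dimension four we fix three constants, depending on $\alpha$ as follows:
\begin{equation}\label{cases}
\begin{array}{lllll}
\text{Case I:}& 0<\alpha\le2/5,&\lambda=1/3,&\varrho=0.215,&T=1.30;\\
\text{Case II:}& 2/5<\alpha\le2/3,&\lambda=1/5,&\varrho=0.131,&T=1.43.
\end{array}
\end{equation}
We also set
\begin{equation}\label{hats}
\widehat K:=\frac{K-D(0)}{k(0)},\qquad D_+:=\big(D-D(0)\big)_+ .
\end{equation}
Notice that now $M(c)=(1+c)^2(2-c)/4$ and $dM=\frac34(1-c^2)\,dc$.

\begin{proof}[Proof of Theorem~\ref{T1} for $n=4$]
We divide the proof into three steps.

\medskip\noindent
{\it Step 1. Upper bound.} We have $D\le D(0)+D_+$ and $\varphi\ge0$. The kernel $D_+$ is nondecreasing and vanishes for $c\le0$, so \eqref{schur} applies to it. In \eqref{key} we estimate the contribution of $D(0)$ by \eqref{consteq}, and that of $D_+$ by \eqref{schur}. With
$$w_x:=\Lambda(x)\,k(0)\widehat K-\varphi^2(x)D_+ ,$$
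the result is
\begin{equation}\label{step1}
\iint w_x(c)(1-\tau)\le2\pi\Big(\int_0^1D_+\,dc+\frac{D(0)}5\Big)\int\varphi^2
\le2\pi\cdot0.99\,k(0)\,T\int\varphi^2 .
\end{equation}
The last inequality is Lemma~\ref{L4}(iii).

\medskip\noindent
{\it Step 2. Estimates on the weight.} We fix $x$ and put
$$\overline w:=\frac{w_x}{0.99\,k(0)\Lambda},\qquad \delta:=\frac{\varrho\varphi^2}{\Lambda},\qquad\eta:=1-1.16\,\delta^2 .$$
Since $\varphi^2/\Lambda$ increases with $\varphi$, we have $\delta\le0.645$, and so $\eta>0$. Let $N(c):=1+c(1-c)/2$. We claim that, for any $c\in[-1,1)$,
\begin{align}
(1-c)\,\overline w&\ge\eta\,N^2,\label{W1}\\
\overline w&\ge\tfrac38(1-c^2)\big(\tfrac23+3M\big).\label{W2}
\end{align}

Let $c\le0$. By Lemma~\ref{L4}(i), $\overline w\ge(1+c)/(1-c)$. This gives \eqref{W1}, because
$$N^2=(1+c)\,\frac{4-3c^2+c^3}4\le1+c .$$
For \eqref{W2} it suffices to show that $\frac8{3t^2}\ge\frac23+3M$, where $t:=1-c\in[1,2]$. Since $M=(2-t)^2(1+t)/4$, this follows from
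$$9t^2(2-t)(1+t)\le8(2+t),$$
which holds because $t^2(2-t)\le\frac{32}{27}$ and $\frac{1+t}{2+t}\le\frac34$.

Let $c\ge0$. By Lemma~\ref{L4}(ii),
$$\overline w\ge1+(1-\delta)\,\frac{2c+c^2/3}{1-c}\ge1 .$$
Since $N^2\le1+c-\frac34c^2$, we deduce that
$$
(1-c)\overline w-N^2\ge\Big(\frac34+\frac{1-\delta}3\Big)c^2-2\delta c\ge-\frac{\delta^2}{\frac34+\frac{1-\delta}3}\ge-1.16\,\delta^2 .
$$
As $N\ge1$, this proves \eqref{W1}. Finally, using $M\le\frac12+\frac34c$ and $c^3\ge\frac c3-\frac2{27}$, the right side of \eqref{W2} is at most
$$\frac{(1-c^2)(13+13.5\,c)}{16}\le\frac{14+9c-13c^2}{16}<1\le\overline w .$$

\medskip\noindent
{\it Step 3. Lower bound and conclusion.} We have $2M=(1+c)N$. Hence \eqref{W1} says that $\overline w$ satisfies \eqref{hyp} with $\beta=2\eta$. By \eqref{W2} and \eqref{bath},
$$2\int_{-1}^1\overline w\,H_2\,dc\ge\int_{-1}^1\big(\tfrac23+3M\big)H_2\,dM\ge\tfrac23\varphi_2+\tfrac32\varphi_2^2 .$$
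Proposition~\ref{calib} therefore gives, for any $x\in\Sigma$,
$$
\int w_x(c)(1-\tau)\,d\sigma(y)\ge2\pi\cdot0.99\,k(0)\,\Lambda\Big[2\eta(\varphi_1^2+\varphi_2^2)+\tfrac32\varphi_2^2+\tfrac23\varphi_2\Big].
$$
The right side is nonnegative. By Lemma~\ref{L5}, it is strictly larger than $2\pi\cdot0.99\,k(0)\,T\varphi^2(x)$ wherever $\varphi(x)>0$. Integrating in $x$ and comparing with \eqref{step1}, we conclude that $\varphi\equiv0$.
\end{proof}

\begin{remark}\label{limit}
The value $2/3$ is what the estimates of the Appendix allow, and we do not expect it to be a threshold of the problem. However, this argument cannot reach $\alpha=1$ in $\R^4$. By \eqref{hardy} below, $\HH(D)/k(0)$ grows like $1/(1-\alpha)$, while the constant given by Proposition~\ref{calib} stays bounded.
\end{remark}

\section{Regularity and symmetry - Proof of Theorems~\ref{T2} and~\ref{T3}}\label{S5}

We rely on the following known results. A minimizing set is a local minimizer of the fractional perimeter of order $\alpha=2s$.
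\begin{itemize}
\item[(a)] \cite{CRS,BFV,FV} Suppose that all nontrivial minimizing cones in $\R^j$ are half-spaces. Then minimizing boundaries in $\R^n$ are smooth if $n\le j$, and smooth outside a closed set of dimension at most $n-j-1$ if $n>j$. Also, entire minimizing graphs in $\R^{j+1}$ are flat. The assumption holds for $j=2$ by \cite{SV13}.
\item[(b)] \cite{CRS} The blow-downs of a nontrivial entire minimizing set are nontrivial minimizing cones. If one of them is a half-space, so is the set.
\item[(c)] \cite{CCS25}, \cite[Theorem 1.32]{CFS} Let $n\ge3$. If all smooth stable cones in $\R^j$ are half-spaces for $3\le j\le n$, then every stable solution of \eqref{AC} in $\R^n$ is a one-dimensional monotone layer.
\item[(d)] \cite{SV12,SV14,DSV} Let $s<1/2$ and let $u$ be a solution of \eqref{AC} that is a local minimizer of $\FF$. Along a subsequence of any sequence $R\to\infty$, the functions $u(Rx)$ converge locally in $L^1$ to $\chi_E-\chi_{\R^n\setminus E}$, where $E$ is a nontrivial entire minimizing set. If all these limits $E$ are half-spaces, then $u$ is one-dimensional.
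\end{itemize}

\begin{proof}[Proof of Theorem~\ref{T2}]
By (a) with $j=2$, the singular set of a minimizing cone in $\R^3$ contains no ray. So the cone is smooth away from the origin. Being minimizing, it is stable, and Theorem~\ref{T1} shows that it is a half-space. The same argument with $j=3$ shows that minimizing cones in $\R^4$ are half-spaces. The claims follow from (a) with $j=4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Part (i) follows from Theorem~\ref{T1} and (c). For part (ii), we may add dummy variables and suppose that $n=5$. The deduction is the usual one, see \cite{DFV,DSV}, and we give its two steps.

\medskip\noindent
{\it Step 1. Claim: $u$ is a local minimizer.} The function $\partial_{x_5}u$ is a positive solution of the linearized equation, so $u$ is stable. Hence the limits $u^\pm$ of $u$ as $x_5\to\pm\infty$ are stable solutions in $\R^4$ with values in $[-1,1]$. By the strong maximum principle and (i), each of them is a constant $\pm1$ or a layer. Regarded as functions in $\R^5$, they are therefore local minimizers, by \cite[Theorem 1]{PSV}.

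Let $v$ minimize $\FF(\cdot,B_r)$ among the functions equal to $u$ outside $B_r$. We have
$$\FF(\min\{v,u^+\},B_r)+\FF(\max\{v,u^+\},B_r)\le\FF(v,B_r)+\FF(u^+,B_r),$$
and $\max\{v,u^+\}$ is a competitor for $u^+$. Thus $\min\{v,u^+\}$ is again a minimizer. Arguing in the same way with $u^-$, we may suppose that $u^-\le v\le u^+$.

As in \cite[Section 2]{PSV}, $v$ is continuous and solves the equation in $B_r$. By the strong maximum principle, $u^-<v<u^+$ in $\overline{B_r}$. So $u(\cdot+te_5)>v$ in $\R^5$ for large $t$. As $t$ decreases, a first contact at some $t>0$ could only occur inside $B_r$, which the strong maximum principle excludes. Hence $v\le u$. Similarly $v\ge u$, and the claim follows.

\medskip\noindent
{\it Step 2. Claim: any set $E$ given by (d) is a half-space.} By \eqref{mono}, $E+te_5\subset E$ for $t>0$. A blow-down cone $C$ of $E$ has the same property, and it is smooth away from the origin by Theorem~\ref{T2}. On its link we have $\nu\cdot e_5\le0$.

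If $\nu\cdot e_5$ vanishes at some point, then \eqref{jac0} forces it to vanish identically. In this case $C$ is invariant along $e_5$, so its vertex is a regular point and $C$ is a half-space. Otherwise $\nu\cdot e_5<0$ everywhere. Then \eqref{jac} with $g=1$ gives $\iint(1-\tau)K\,\nu(x)\cdot e_5=0$, so $\tau\equiv1$ and $C$ is again a half-space. By (b), $E$ is a half-space.

\medskip
The two claims and (d) give (ii).
\end{proof}

\section{Appendix}

Here $\Gamma$ and $\mathrm B$ are Euler's functions and $\psi:=\Gamma'/\Gamma$. We recall that $\psi$ is increasing and $\psi'$ is decreasing on $(0,\infty)$.

\subsection{Two formulas}

For $q>|e|$,
\begin{equation}\label{beta}
\int_\R\frac{\cosh(et)}{(2\cosh t)^q}\,dt=\frac12\,\mathrm B\Big(\frac{q+e}2,\frac{q-e}2\Big).
\end{equation}
In particular $k(0)=\Gamma(p/2)^2/(2\Gamma(p))$.

Next, in polar coordinates, $\HH(D)$ equals
$$P.V.\int_{\R^{n-1}}\frac{1-|Y|^{-a}}{|X-Y|^{n+\alpha}}\,dY,\qquad|X|=1 .$$
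This is the constant in the fractional Hardy inequality of order $(1+\alpha)/2$ in $\R^{n-1}$. Its value is $\pi^{\frac{n-1}2}|\Gamma(-\frac{1+\alpha}2)|\,\Gamma(\frac p2)^2/\big(\Gamma(p)\Gamma(\frac a2)^2\big)$, see \cite{FLS}. Hence
\begin{equation}\label{hardy}
\frac{\HH(D)}{k(0)}=\frac{4\pi^{\frac{n-1}2}\,\Gamma\big(\frac{1-\alpha}2\big)}{(1+\alpha)\,\Gamma\big(\frac a2\big)^2}.
\end{equation}

\subsection{The kernels in dimension three}

\begin{lemma}\label{L3}
Let $n=3$ and $\alpha\in(0,1)$. Then
\begin{itemize}
\item[(i)] $D\le(\frac4\pi-1)\,k$;
\item[(ii)] $k(c)(1+c)\sqrt{1-c^2}\ge3\,k(0)M^2(c)$;
\item[(iii)] $\HH(D)\le1.7\,k(0)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The ratio $K/k$ is the mean of $\cosh(at)$ with respect to the weight $P(t,c)$. The quotient $P(t,c)/P(t,-1)$ is nonincreasing in $|t|$, so this mean is largest at $c=-1$. There, by \eqref{beta}, it equals $\Gamma(1+\alpha)/\Gamma(\frac{3+\alpha}2)^2$. This is decreasing in $\alpha$, and is $4/\pi$ at $\alpha=0$.

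(ii) Let $c\le0$. Then $\cosh t-c\le(1-c)\cosh t$ and $p\le2$, so $k\ge k(0)(1-c)^{-2}$. Also $M\le(1+c)/2$, by convexity. Thus
$$\frac{k\,(1+c)\sqrt{1-c^2}}{k(0)M^2}\ge\frac4{\sqrt{(1+c)(1-c)^3}}\ge\frac{16}{\sqrt{27}}>3 .$$
Let $c\ge0$. The substitution $\sinh(t/2)=\sqrt{1-c}\;r$ shows that $(1-c)^{p-1/2}k(c)$ is increasing. So $k\ge k(0)/(1-c)$, and the left side of (ii) is at least $k(0)(1+c)^2$. Moreover,
$$M\le\min\Big\{1,\frac12+\frac{2c}\pi\Big\}\le\frac{1+c}{1+\pi/4},$$
and $(1+\pi/4)^2>3$.

(iii) The logarithmic derivative of \eqref{hardy} in $\alpha$ is $\frac12\psi(\frac{1-\alpha}4)-\frac12\psi(\frac{1-\alpha}2)-\frac1{1+\alpha}$, which is negative. The value of \eqref{hardy} at $\alpha=0$ is $4\pi^{3/2}/\Gamma(1/4)^2<1.695$.
\end{proof}

\subsection{The kernels in dimension four}

\begin{lemma}\label{L4}
Let $n=4$, with the notation of \eqref{cases} and \eqref{hats}. Then
\begin{itemize}
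\item[(i)] $\widehat K\ge0.99\,\dfrac{1+c}{1-c}$ for $c\in[-1,0]$;
\item[(ii)] $\widehat K-1\ge\dfrac{2c+c^2/3}{1-c}$ and $D_+\le\varrho\,k(0)(\widehat K-1)$ for $c\in[0,1)$;
\item[(iii)] $\displaystyle\int_0^1D_+\,dc+\frac{D(0)}5\le0.99\,T\,k(0)$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with (ii). We expand $P$ in powers of $c$ and use \eqref{beta}, with $p+a=3$ and $p-a=1+\alpha$. This gives
$$K=k(0)\sum_{j\ge0}a_jc^j,\qquad D=k(0)\sum_{j\ge0}\varrho_ja_jc^j,$$
where
$$
a_j=\frac{2^j\,\Gamma(\frac{3+j}2)\Gamma(\frac{1+\alpha+j}2)}{j!\;\Gamma(1+\frac\alpha4)^2},
\qquad
\varrho_j=1-\frac{\Gamma(\frac{p+j}2)^2}{\Gamma(\frac{3+j}2)\Gamma(\frac{1+\alpha+j}2)} .
$$
In particular $\widehat K=1+\sum_{j\ge1}a_jc^j$.

The coefficient $a_1=2\Gamma(1+\frac\alpha2)/\Gamma(1+\frac\alpha4)^2$ increases with $\alpha$ and equals $2$ at $\alpha=0$. It is at most $2.03$ in Case I and at most $2.08$ in Case II. Since $\Gamma(1+\frac\alpha4)\le1$, we have $a_2\ge3\pi/4$ and $a_3\ge8/3$. Moreover,
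$$\frac{a_{j+2}}{a_j}=\frac{(j+3)(j+1+\alpha)}{(j+1)(j+2)}\ge1 .$$
Thus $a_j\ge7/3$ for $j\ge2$, which gives the first inequality in (ii).

Since $\psi'$ is decreasing, $\varrho_j$ decreases with $j$. Also, $\varrho_1=1-\Gamma(\frac32+\frac\alpha4)^2/\Gamma(1+\frac\alpha2)$ decreases with $\alpha$. Its values at $\alpha=0$ and $\alpha=2/5$ are $0.2146\ldots$ and $0.1304\ldots$, so $\varrho_j\le\varrho$ for $j\ge1$. This completes the proof of (ii).

\medskip
We turn to (i). Let $f(t):=K'(-t)/K'(0)$ for $t\in[0,1]$, and let $\ell:=p+1$. By \eqref{Krho},
$$K'(c)=2p\int_0^\infty\rho^3(1+\rho^2-2\rho c)^{-\ell}\,d\rho .$$
Evaluating at $c=0$ and $c=-1$, we find $1/f(1)=(3+\alpha)(5+\alpha)/3$. This is at least $Q$, where $Q:=5$ in Case I and $Q:=6.12$ in Case II.

The function $f^{-1/\ell}$ is concave, being a power mean, with negative exponent, of positive affine functions. Hence, with $\kappa:=Q^{1/\ell}-1\in(0,1)$,
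$$f(t)\le(1+\kappa t)^{-\ell}\le(1+t)^{-\kappa\ell}.$$
The product $\kappa\ell$ decreases with $\ell$. We have $\ell\le16/5$ in Case I and $\ell\le10/3$ in Case II. So $\kappa\ell\ge2+\varepsilon$, with $\varepsilon:=0.09$ in Case I and $\varepsilon:=0.4$ in Case II.

For $c\le0$ put $z:=|c|/(1+|c|)$, so that $(1+c)/(1-c)=1-2z$. Then
$$
\widehat K(c)=1-a_1\int_0^{|c|}f\,dt\ge1-a_1\int_0^z(1-r)^\varepsilon\,dr\ge1-a_1z+\varepsilon z^2 .
$$
Therefore $\widehat K-0.99(1-2z)$ is bounded below by $0.01-0.05z+0.09z^2$ in Case I, and by $0.01-0.1z+0.4z^2$ in Case II. Both polynomials have negative discriminant, and (i) follows.

\medskip
Finally, the left side of (iii) equals $k(0)\big(R(\alpha)-J(\alpha)\big)$, where, by \eqref{hardy},
$$
R(\alpha):=\frac1{k(0)}\int_{-1}^1D\,dc=\frac{2\sqrt\pi\,\Gamma(\frac{1-\alpha}2)}{(1+\alpha)\Gamma(\frac{2-\alpha}4)^2},
\qquad
J(\alpha):=\frac1{k(0)}\Big(\frac45D(0)+\int_{-1}^0D\,dc\Big).
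$$
The function $R$ is convex, because
$$(\log R)''=\tfrac14\psi'\big(\tfrac{1-\alpha}2\big)-\tfrac18\psi'\big(\tfrac{2-\alpha}4\big)+(1+\alpha)^{-2}>0 .$$
The function $J$ is decreasing. Indeed, for $c\le0$, the quotient $D(c)/k(0)$ is the mean of
$$\big(\cosh(at)-1\big)\Big(1+\frac{|c|}{\cosh t}\Big)^{-p}$$
with respect to the weight $(\cosh t)^{-p}$. This expression increases with $|t|$ and decreases with $\alpha$, while the normalized weight moves towards $t=0$ as $\alpha$ grows.

To evaluate $J$, we integrate $P$ in $c$ and use \eqref{beta}. With $q:=1+\frac\alpha2$,
$$
\frac{D(0)}{k(0)}=a_0-1,\qquad
\int_{-1}^0D\,dc=\frac1{2+\alpha}\Big[\frac1{1+\alpha}+\mathrm B(q,q)-\frac12\mathrm B\Big(\frac q2,\frac q2\Big)\Big].
$$
These formulas give the following bounds.
$$
\begin{array}{c|ccccc}
\alpha&0&1/10&1/4&2/5&2/3\\\hline
R\le&2&1.825&1.640&1.540&1.650\\
J\ge&&0.726&0.541&0.404&0.236
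\end{array}
$$
On each of the four intervals, $R$ is at most the larger of its endpoint values, and $J$ is at least its value at the right endpoint. So $R-J$ is bounded by $1.274$, $1.284$, $1.236$ and $1.414$, respectively. Since $0.99\cdot1.30=1.287$ and $0.99\cdot1.43=1.4157$, (iii) follows.
\end{proof}

\subsection{An elementary inequality}

\begin{lemma}\label{L5}
Let $\lambda,\varrho,T$ be as in \eqref{cases}. Let $\varphi_1,\varphi_2\in[0,1]$ with $\varphi:=\varphi_1+\varphi_2>0$, and set $\Lambda:=1-\lambda+\lambda\varphi$ and $\eta:=1-1.16\,(\varrho\varphi^2/\Lambda)^2$. Then
$$\Lambda\Big[2\eta(\varphi_1^2+\varphi_2^2)+\tfrac32\varphi_2^2+\tfrac23\varphi_2\Big]>T\varphi^2 .$$
\end{lemma}

\begin{proof}
For fixed $\varphi$, the minimum of $2\varphi_1^2+\frac72\varphi_2^2+\frac23\varphi_2$ is $\varphi^2g(\varphi)$, where $g$ is the $C^1$ function
$$
g(\varphi):=\begin{cases}
2&\text{if }\varphi\le\frac16,\\[1mm]
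\dfrac{14}{11}+\dfrac8{33\varphi}-\dfrac2{99\varphi^2}&\text{if }\frac16\le\varphi\le\frac{31}{21},\\[3mm]
\dfrac72-\dfrac{19}{3\varphi}+\dfrac{29}{6\varphi^2}&\text{if }\frac{31}{21}\le\varphi\le2 .
\end{cases}
$$
Since $\varphi_1^2+\varphi_2^2\le\varphi$, it suffices to prove that
$$\Lambda g-L>T\quad\text{on }(0,2],\qquad L(\varphi):=\frac{\mu\varphi^3}\Lambda ,$$
where $\mu:=0.108$ in Case I and $\mu:=0.04$ in Case II. Indeed, $\mu\ge2.32\varrho^2$. The function $L$ is increasing and convex.

On $(0,\frac13]$ the function $g$ is nonincreasing, $g(\frac13)=\frac{20}{11}$, and $L\le0.006$. In Case I we have $\Lambda g\ge\frac43$ on $(0,\frac16]$ and $\Lambda g\ge\frac{13}{18}\cdot\frac{20}{11}>1.313$ on $[\frac16,\frac13]$. In Case II we have $\Lambda g\ge\frac45\cdot\frac{20}{11}>1.454$. So the claim holds on $(0,\frac13]$.

On $[\frac13,2]$ the function $\Lambda g$ is convex, as one sees by differentiating each of the two expressions twice. Hence it lies above its tangent line $\mathcal T$ at any point $\varphi_0$. Since $\mathcal T-L$ is concave, it is enough to evaluate it at the endpoints of an interval. The last two columns below give lower bounds for these endpoint values.
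$$
\begin{array}{c|c|c|c|c|c}
\text{interval}&\varphi_0&g(\varphi_0)&g'(\varphi_0)&\text{Case I}&\text{Case II}\\\hline
{[1/3,1]}&3/4&1.5600&-0.3352&1.335,\ 1.374&1.482,\ 1.439\\
{[1,3/2]}&5/4&1.4537&-0.1345&1.381,\ 1.346&1.448,\ 1.440\\
{[3/2,2]}&8/5&1.4297&\phantom{-}0.1139&1.341,\ 1.312&1.436,\ 1.499
\end{array}
$$
They all exceed $1.30$ in Case I and $1.43$ in Case II.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFV} Barrios, B., Figalli, A., Valdinoci, E.: Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces. Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 13} (2014)

\bibitem{CC} Cabr\'e, X., Cinti, E.: Sharp energy estimates for nonlinear fractional diffusion equations. Calc. Var. Partial Differential Equations {\bf 49} (2014)

\bibitem{CCS20} Cabr\'e, X., Cinti, E., Serra, J.: Stable $s$-minimal cones in $\R^3$ are flat for $s\sim1$. J. Reine Angew. Math. {\bf 764} (2020)

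\bibitem{CCS25} Cabr\'e, X., Cinti, E., Serra, J.: Stable solutions to the fractional Allen-Cahn equation in the nonlocal perimeter regime. arXiv:2111.06285

\bibitem{CSi} Cabr\'e, X., Sire, Y.: Nonlinear equations for fractional Laplacians II. Trans. Amer. Math. Soc. {\bf 367} (2015)

\bibitem{CSM} Cabr\'e, X., Sol\`a-Morales, J.: Layer solutions in a half-space for boundary reactions. Comm. Pure Appl. Math. {\bf 58} (2005)

\bibitem{CRS} Caffarelli, L., Roquejoffre, J.-M., Savin, O.: Nonlocal minimal surfaces. Comm. Pure Appl. Math. {\bf 63} (2010)

\bibitem{CV} Caffarelli, L., Valdinoci, E.: Regularity properties of nonlocal minimal surfaces via limiting arguments. Adv. Math. {\bf 248} (2013)

\bibitem{CFS} Caselli, M., Florit-Simon, E., Serra, J.: Yau's conjecture for nonlocal minimal surfaces. arXiv:2306.07100

\bibitem{CDSV} Chan, H., Dipierro, S., Serra, J., Valdinoci, E.: Nonlocal approximation of minimal surfaces: optimal estimates from stability. arXiv:2308.06328

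\bibitem{CSV} Cinti, E., Serra, J., Valdinoci, E.: Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces. J. Differential Geom. {\bf 112} (2019)

\bibitem{DPW} D\'avila, J., del Pino, M., Wei, J.: Nonlocal $s$-minimal surfaces and Lawson cones. J. Differential Geom. {\bf 109} (2018)

\bibitem{DFV} Dipierro, S., Farina, A., Valdinoci, E.: A three-dimensional symmetry result for a phase transition equation in the genuinely nonlocal regime. Calc. Var. Partial Differential Equations {\bf 57} (2018)

\bibitem{DSTV} Dipierro, S., Serra, J., Tsiamis, R., Valdinoci, E.: Stable $s$-minimal hypersurfaces in dimensions seven and eight. arXiv:2611.17249

\bibitem{DSV} Dipierro, S., Serra, J., Valdinoci, E.: Improvement of flatness for nonlocal phase transitions. Amer. J. Math. {\bf 142} (2020)

\bibitem{FFMMM} Figalli, A., Fusco, N., Maggi, F., Millot, V., Morini, M.: Isoperimetry and stability properties of balls with respect to nonlocal energies. Comm. Math. Phys. {\bf 336} (2015)

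\bibitem{FS} Figalli, A., Serra, J.: On stable solutions for boundary reactions: a De Giorgi-type result in dimension $4+1$. Invent. Math. {\bf 219} (2020)

\bibitem{FV} Figalli, A., Valdinoci, E.: Regularity and Bernstein-type results for nonlocal minimal surfaces. J. Reine Angew. Math. {\bf 729} (2017)

\bibitem{FLS} Frank, R.~L., Lieb, E.~H., Seiringer, R.: Hardy-Lieb-Thirring inequalities for fractional Schr\"odinger operators. J. Amer. Math. Soc. {\bf 21} (2008)

\bibitem{H} H\'elein, F.: In\'egalit\'e isop\'erim\'etrique et calibration. Ann. Inst. Fourier {\bf 44} (1994)

\bibitem{P} Palatucci, G.: A singular Lawson cone minimizing the fractional perimeter in dimension seven. arXiv:2611.33496

\bibitem{PSV} Palatucci, G., Savin, O., Valdinoci, E.: Local and global minimizers for a variational energy involving a fractional norm. Ann. Mat. Pura Appl. {\bf 192} (2013)

\bibitem{Sa} Savin, O.: Rigidity of minimizers in nonlocal phase transitions. Anal. PDE {\bf 11} (2018); part II, Anal. Theory Appl. {\bf 35} (2019)

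\bibitem{SV12} Savin, O., Valdinoci, E.: $\Gamma$-convergence for nonlocal phase transitions. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 29} (2012)

\bibitem{SV13} Savin, O., Valdinoci, E.: Regularity of nonlocal minimal cones in dimension 2. Calc. Var. Partial Differential Equations {\bf 48} (2013)

\bibitem{SV14} Savin, O., Valdinoci, E.: Density estimates for a variational model driven by the Gagliardo norm. J. Math. Pures Appl. {\bf 101} (2014)

\bibitem{SS} Schoen, R., Simon, L.: Regularity of stable minimal hypersurfaces. Comm. Pure Appl. Math. {\bf 34} (1981)

\bibitem{SiV} Sire, Y., Valdinoci, E.: Fractional Laplacian phase transitions and boundary reactions: a geometric inequality and a symmetry result. J. Funct. Anal. {\bf 256} (2009)

\bibitem{T} Tsiamis, R.: Stable $s$-minimal cones in $\R^3$ are flat for $s$ close to zero. arXiv:2608.21340

\end{thebibliography}
\end{document}
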